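\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ns}{\nabla^{\mathrm{sym}}}
\newcommand{\jv}{\langle v\rangle}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Darcy and Fourier laws from the Boltzmann equation]{Darcy and Fourier laws from the Boltzmann equation in a porous medium with specular reflection boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive a nonlinear Darcy--Fourier system from the hard-sphere Boltzmann equation in a periodic array of specularly reflecting convex obstacles, with mean free path comparable to the pore size. The variations of density and temperature may be arbitrarily large, and convergence holds at rate $O(\e)$ as long as the limit is smooth and positive. The main tool is a momentum estimate, uniform in the number of obstacles, obtained from the test function of Chen--Kim \cite{CK} and the symmetric Poisson system of \cite{BCMT}.
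\end{abstract}

\maketitle

\section{Introduction}

We study the scaled Boltzmann equation
\begin{equation}\label{B}
\e\p_tF+v\cdot\nabla_xF=\frac1\e Q(F,F),\qquad (t,x,v)\in\R_+\times\Om^\e\times\R^3,
\end{equation}
in the porous medium $\Om^\e=(\R^3\setminus\e\cO)/\mathbb Z^3\subset\T^3$, where $1/\e\in\mathbb N$. The solid $\cO$ is $\mathbb Z^3$-periodic. Its part in $[0,1]^3$ is a nonempty finite union of disjoint compact convex bodies with smooth boundary, all contained in $(0,1)^3$. Thus $\e$ is both the pore size and the Knudsen number. With $n(x)$ the unit normal, the walls reflect specularly:
\begin{equation}\label{spec}
F(t,x,v)=F(t,x,R_xv),\qquad R_xv=v-2(n(x)\cdot v)n(x),\qquad x\in\p\Om^\e .
\end{equation}
We use the symmetrized hard-sphere operator
\[
Q(F,G)=\frac12\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,\big[F'G_*'+F_*'G'-FG_*-F_*G\big]\dd\omega\dd v_*,
\]
where $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. All kinetic equations are understood in the mild sense: the solution is absolutely continuous along almost every billiard trajectory, with the derivative prescribed by the equation. This includes \eqref{spec}.

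\subsection{Cell problem}
For $\rho,T>0$ let
\[
M_{\rho,T}(v)=\frac{\rho}{(2\pi T)^{3/2}}e^{-\frac{|v|^2}{2T}},\qquad \mu=M_{1,1},\qquad Lf=-\frac{2}{\sqrt\mu}Q(\mu,\sqrt\mu f).
\]
The fluid part of the periodic cell is $Y=(\R^3\setminus\cO)/\mathbb Z^3$. We write
\[
\overline G=\frac1{|Y|}\iint_{Y\times\R^3}G\dd y\dd v,\qquad \psi=\Big(1,\frac{|v|^2}2\Big).
\]
Set $s_1=v\sqrt\mu$ and $s_2=\frac12(|v|^2-5)v\sqrt\mu$. The vector-valued correctors $\chi_1,\chi_2$ solve
\begin{equation}\label{cell}
v\cdot\nabla_y\chi_i+\rho L\chi_i=s_i\quad\text{in }Y\times\R^3,\qquad \overline{\psi\sqrt\mu\,\chi_i}=0 .
\end{equation}
They define the $3\times3$ blocks $\sK_{ij}(\rho)=\overline{s_i\otimes\chi_j}$ of a $6\times6$ matrix $\sK(\rho)$.

\subsection{Darcy--Fourier system}
The walls absorb momentum, but neither mass nor energy. The limit is therefore a pair of conservation laws on $\T^3$,
\begin{equation}\label{DF}
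\p_t\rho+\Div j=0,\qquad \p_t\big(\tfrac32\rho T\big)+\Div\big(\tfrac52Tj+q\big)=0 .
\end{equation}
With the pressure $p=\rho T$, the mass flux $j$ and the heat flux $q$ are
\begin{equation}\label{flux}
\begin{pmatrix}j\\ q/T\end{pmatrix}=-\rho\sqrt T\;\sK(\rho)\begin{pmatrix}\nabla\log p\\ \nabla\log T\end{pmatrix}.
\end{equation}
The diagonal blocks give the laws of Darcy and Fourier. The other two couple the flow to the temperature gradient and the heat flux to the pressure gradient.

\subsection{Main Results}
The first theorem justifies this system.

\begin{theorem}\label{thm1}
{\rm(i)} For every $\rho>0$, problem \eqref{cell} has a unique solution with $\mu^{-1/4}\chi_i$ bounded. The matrix $\sK(\rho)$ is smooth in $\rho$, symmetric and positive definite. Consequently \eqref{DF}--\eqref{flux} is parabolic, and has a local smooth solution for any smooth positive data.

{\rm(ii)} Let $(\rho,T)$ be a smooth positive solution of \eqref{DF}--\eqref{flux} on $[0,t_*]\times\T^3$, and let $M=M_{\rho,T}$. For all sufficiently small $\e$, problem \eqref{B}--\eqref{spec} with datum $M|_{t=0}$ has a solution $F^\e\ge0$ on $[0,t_*]$, and
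\begin{equation}\label{rate}
|F^\e(t,x,v)-M(t,x,v)|\le C\e\exp\Big(-\frac{|v|^2}{8\max T}\Big).
\end{equation}
It is unique among solutions bounded by a Gaussian in $v$. Moreover, extending $F^\e$ by zero to the obstacles,
\begin{equation}\label{weak}
\frac1\e\int vF^\e\dd v\rightharpoonup|Y|\,j,\qquad \frac1\e\int v\,\frac{|v|^2-5T}2F^\e\dd v\rightharpoonup|Y|\,q
\end{equation}
weakly-$*$ in $L^\infty((0,t_*)\times\T^3)$.
\end{theorem}

There is no smallness assumption and no bound on $\max T/\min T$. The datum contains no corrector, so the solution has an initial layer.

Darcy's law has been derived from fluid equations by Tartar \cite{Ta}, and in the compressible case by Masmoudi \cite{Ma} and Feireisl--Novotn\'y--Takahashi \cite{FNT}. Those equations do not apply when the mean free path is comparable to the pores. In that regime, diffusion models with kinetic cell problems were obtained by formal expansion, notably by Charrier--Dubroca \cite{CD}; see also \cite{TC}. The rigorous diffusion limits in such geometries that we know of concern linear models, such as the collisionless gases of \cite{BBP,BDG}. To our knowledge, Theorem \ref{thm1} is the first rigorous derivation of a porous medium law from the nonlinear Boltzmann equation.

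The difficulty is the stability of $M$ over $\e^{-2}$ collision times. The $L^2$ identity for a perturbation $\sqrt Mf$ contains the singular term $\e^{-1}\iint(v\cdot\nabla_x\log M)f^2$. By parity, the part of it that collisions do not control is linear in the momentum $b$ of $f$. One must therefore show that the walls damp $b$ as fast as collisions damp the microscopic part, although specular walls dissipate nothing in $L^2$.

For this we use the idea of Chen--Kim \cite{CK}. They extended the test function method of \cite{EGKM} to specular walls in a fixed domain, by means of the Korn inequality of \cite{DV} and the symmetric Poisson system of Bernou--Carrapatoso--Mischler--Tristani \cite{BCMT}. In a porous medium, Korn's inequality holds at the scale of the pores. As a result the same test function gives a bound on $b$ that is uniform in the number of obstacles and tolerates a varying background (Lemma \ref{macro}). We combine it with Guo's $L^2$--$L^\infty$ argument \cite{Guo}, the unfolding of billiards of Burago--Ferleger--Kononenko \cite{BFK}, and a variant of Caflisch's decomposition \cite{Ca} with a velocity cutoff as in \cite{GJJ}.

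The second theorem recovers the classical coefficients for a dense gas. For $e\in\R^3$, solve in $Y$
\begin{gather}
-2\Div\ns u+\nabla\pi=e,\quad \Div u=0;\qquad u\cdot n=0,\quad (\ns u)n\parallel n\ \text{ on }\p Y,\label{stokes}\\
\Delta\varphi=0;\qquad (e+\nabla\varphi)\cdot n=0\ \text{ on }\p Y,\label{harm}
\end{gather}
where $\ns u=\frac12(\nabla u+\nabla u^{T})$. Let $\mathsf Se$ and $\mathsf He$ be the means over $Y$ of $u$ and of $e+\nabla\varphi$. These symmetric matrices are the Stokes permeability with slip and the effective conductivity. With $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$, the Chapman--Enskog viscosity and heat conductivity are
\[
\eta=\frac1{10}\int A:L^{-1}A\dd v,\qquad \kappa=\frac13\int s_2\cdot L^{-1}s_2\dd v .
\]

\begin{theorem}\label{thm2}
As $\rho\to\infty$,
\[
\sK_{11}=\frac\rho\eta\,\mathsf S+O(1),\qquad \sK_{12}=\sK_{21}^{T}=O(1),\qquad \sK_{22}=\frac\kappa\rho\,\mathsf H+O(\rho^{-2}).
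\]
\end{theorem}

The leading diagonal terms in \eqref{flux} are thus $j=-\frac{\rho}{\eta\sqrt T}\mathsf S\nabla p$ and $q=-\kappa\sqrt T\,\mathsf H\nabla T$.

\begin{remark}
Convexity enters the estimates only through Lemma \ref{billiard}. We do not treat non-convex obstacles or accommodating walls, and we do not claim that large solutions of \eqref{DF}--\eqref{flux} stay smooth for all time.
\end{remark}

\textbf{Outline}. Section \ref{s2} collects elliptic, billiard and collision estimates. Section \ref{s3} proves the macroscopic and $L^\infty$ estimates and solves the cell problem. Theorem \ref{thm1} is proved in Section \ref{s4}, and Theorem \ref{thm2} in Section \ref{s5}.

\section{Preliminary results}\label{s2}

In the variables $\tau=t/\e^2$, $y=x/\e$, equation \eqref{B} becomes
\[
DF=Q(F,F),\qquad D=\p_\tau+v\cdot\nabla_y,\qquad y\in\Om_m:=(\R^3\setminus\cO)/m\mathbb Z^3,
\]
with $m=1/\e$. Note that $\Om_1=Y$. We write $\|\cdot\|$ for the $L^2$ norm on $\Om_m$ or $\Om_m\times\R^3$, and $\|f\|_\nu=\|\jv^{1/2}f\|$ with $\jv=(1+|v|^2)^{1/2}$. The product in $L^2_v$ is $\langle\cdot,\cdot\rangle$. \emph{All constants are independent of $m$.}

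\subsection{Korn's inequality}
Let $\mathcal X=\{u\in H^1(\Om_m;\R^3):u\cdot n=0\text{ on }\p\Om_m\}$.

\begin{lemma}\label{korn}
For $u\in\mathcal X$ we have $\|u\|_{H^1}\le C\|\ns u\|$.
\end{lemma}

\begin{proof}
Consider the connected Lipschitz domain $(0,2)^3\setminus\cO$. The flow of a rigid motion that is tangent to its obstacles preserves each of them, and so fixes their centroids. These are not coplanar, so the rigid motion is zero. Korn's second inequality and Rellich's theorem then give the asserted inequality on this block, for fields tangent to the obstacles. Lift $u$ to $\R^3\setminus\cO$ and sum over the $m^3$ translates of the block.
\end{proof}

\subsection{Elliptic estimates}
Given a vector field $b$ and a scalar $a$ in $L^2(\Om_m)$, define $\phi_b$ and $\phi_a$ by
\begin{align}
-\Div\ns\phi_b&=b, &&\phi_b\cdot n=0,\quad(\ns\phi_b)n\parallel n\ \text{ on }\p\Om_m,\label{sp}\\
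\phi_a-\Delta\phi_a&=a, &&\p_n\phi_a=0\ \text{ on }\p\Om_m.\label{neu}
\end{align}
The screening in \eqref{neu}, as in \cite{DMS}, keeps the constants uniform. Put
\[
[a]^2:=-\int a\,\Delta\phi_a=\|\nabla\phi_a\|^2+\|\Delta\phi_a\|^2 .
\]
We use the following fact from \cite[Theorem 2.11]{BCMT} and \cite[Section 2]{CK}. On a fixed smooth bounded domain, a variational solution of \eqref{sp} lies in $H^2$, satisfies the boundary conditions almost everywhere, and obeys $\|\phi_b\|_{H^2}\le C(\|b\|+\|\phi_b\|_{H^1})$.

\begin{lemma}\label{ell}
Both problems are uniquely solvable, and
\begin{gather*}
\|\phi_b\|_{H^1}\le C\|b\|_{\mathcal X'},\qquad \|\phi_b\|_{H^2}\le C\|b\|,\\
\|\phi_a\|_{H^1}\le\|a\|_{(H^1)'},\qquad \|\nabla\phi_a\|_{H^1}\le C[a]\le C\|a\| .
\end{gather*}
Moreover,
\begin{equation}\label{div}
\Big|\int a\Div u\Big|\le C[a]\,\|u\|_{H^1}\qquad\text{for }u\in\mathcal X .
\end{equation}
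\end{lemma}

\begin{proof}
Existence and the $H^1$ bounds follow from Lemma \ref{korn} and the Lax--Milgram theorem. Take $\zeta\in C_c^\infty((0,1)^3)$ equal to $1$ near the obstacles. Then $\zeta\phi_b$ solves \eqref{sp} on a fixed smooth bounded domain, with a source bounded in $L^2$ by the norms of $b$, $\phi_b$ and $\nabla\phi_b$ on the cell. The quoted fact gives an $H^2$ bound near the obstacles, and interior regularity gives it elsewhere. Summing over the cells yields $\|\phi_b\|_{H^2}\le C(\|b\|+\|\phi_b\|_{H^1})$.

The same argument for the Neumann Laplacian, applied to $\phi_a$ minus its local mean, gives $\|\nabla^2\phi_a\|\le C(\|\Delta\phi_a\|+\|\nabla\phi_a\|)$. Also $\|a\|^2=\|\phi_a\|^2+2\|\nabla\phi_a\|^2+\|\Delta\phi_a\|^2\ge[a]^2$. Finally, $\int a\Div u=-\int\nabla\phi_a\cdot u-\int\Delta\phi_a\Div u$, which proves \eqref{div}.
\end{proof}

\subsection{Billiard estimate}
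Consecutive reflections occur on different obstacles, which are a positive distance apart. A tangent ray continues straight. Hence the billiard flow $(X,V)(s;y,v)$ in $\R^3\setminus\cO$ is globally defined. It preserves $|v|$ and Lebesgue measure.

\begin{lemma}\label{billiard}
For $y\notin\cO$, $0<|s|\le N$ and measurable $g\ge0$,
\[
\int_{|v|\le N}g(X(s;y,v))\dd v\le\frac{C_N}{|s|^3}\int_{|y'-y|\le N^2}g(y')\dd y' .
\]
\end{lemma}

\begin{proof}
Take $s>0$. The itinerary of $v$ is the sequence $O_1,\dots,O_k$ of obstacles at which the velocity changes before time $s$. At most $C_N$ itineraries occur. Fix one.

Following \cite{BFK}, take copies $E_0,\dots,E_k$ of $\R^3$ and glue $E_{i-1}$ to $E_i$ along $O_i$. By Reshetnyak's theorem \cite[II.11.1]{BH}, the result is a CAT$(0)$ space in which each $E_i$ embeds isometrically. Lift a trajectory by placing its $i$-th segment in $E_i$. The distance from $z\in E_{i-1}$ to $z'\in E_i$ is $\min_{o\in O_i}(|z-o|+|o-z'|)$. For points on consecutive segments, the reflection law says that the reflection point is optimal in this convex problem. So the lift is a local geodesic, and hence a geodesic \cite[II.1.4]{BH}.

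The distance between two geodesics is convex in time \cite[II.2.2]{BH}. For initial velocities $v,\tilde v$ it equals $\sigma|v-\tilde v|$ at small times $\sigma$. Therefore
\[
|X(s;y,v)-X(s;y,\tilde v)|\ge s|v-\tilde v|
\]
whenever $v$ and $\tilde v$ share the itinerary. The inverse of $v\mapsto X(s;y,v)$ is thus $s^{-1}$-Lipschitz on each itinerary, and the lemma follows.
\end{proof}

Bounded mild solutions have bounded traces satisfying \eqref{spec}. Thus, if $Df=g$ with $f,g$ bounded by a Gaussian,
\begin{equation}\label{green}
\frac{d}{d\tau}\iint f\Psi=\iint(fD\Psi+g\Psi)
\end{equation}
for test functions that are $H^1$ in $y$ and \emph{specular}, meaning $\Psi(y,v)=\Psi(y,R_yv)$ on the wall. Indeed, the boundary integrand is odd under $R_y$. Invariance of the measure also gives $\frac d{d\tau}\|f\|^2=2\iint fg$.

\subsection{Collision estimates}
Let $(\rho,T)$ range over a compact set $\mathcal U\subset(0,\infty)^2$. Let $M=M_{\rho,T}$ and $w=e^{\vartheta|v|^2}$ with $0<\vartheta<1/(4\max_{\mathcal U}T)$. Set
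\[
\Gamma_M(f,g)=M^{-1/2}Q(\sqrt Mf,\sqrt Mg),\qquad L_Mf=-2\Gamma_M(\sqrt M,f)=\nu f-Kf .
\]
With $\xi=v/\sqrt T$, the orthogonal projection onto the kernel of $L_M$ is
\[
\PP f=\Big(a+b\cdot\xi+c\,\frac{|\xi|^2-3}{\sqrt6}\Big)\sqrt{M_{1,T}},\qquad f^\perp=f-\PP f .
\]
We recall the standard facts \cite{CIP,Guo}, which hold uniformly on $\mathcal U$. We have $\nu_0\jv\le\nu\le C\jv$ and $\PP\Gamma_M=0$. The operator $L_M$ is self-adjoint and $\langle L_Mf,f\rangle\ge c_0|\jv^{1/2}f^\perp|_{L^2_v}^2$. Furthermore
\begin{gather}
w|Kf|\le\int k(v,u)\,w(u)|f(u)|\dd u,\qquad \int k(v,u)\dd u\le\frac C{\jv},\label{grad}\\
w|\Gamma_M(f,g)|+w|Q(f,g)|\le C\jv\,|wf|_{L^\infty_v}|wg|_{L^\infty_v},\label{bil}\\
|\jv^{-1/2}\Gamma_M(f,g)|_{L^2_v}\le C|\jv^{1/2}f|_{L^2_v}|\jv^{1/2}g|_{L^2_v}.\label{bil2}
\end{gather}
Here $k$ is a fixed kernel with $0\le k\le C|v-u|^{-1}e^{-c_0|v-u|^2}$. Estimate \eqref{grad} also holds with $w=1$, and for the gain and loss parts of $K$ separately. The bound on $Q$ in \eqref{bil} holds for every $\vartheta>0$.

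\section{Macroscopic estimate and $L^\infty$ estimate}\label{s3}

In Lemmas \ref{macro} and \ref{linf}, $(\rho,T)$ is a $C^1$ function of $(\tau,y)\in[0,\tau_*]\times\overline{\Om_m}$ with values in $\mathcal U$, and $f$ solves
\begin{equation}\label{lin}
Df+L_Mf=S,
\end{equation}
with $wf$ and $w\jv^{-1}S$ bounded. Constants do not depend on $\tau_*$.

\subsection{Macroscopic estimate}

\begin{lemma}\label{macro}
Suppose $|\nabla_{\tau,y}T|\le\delta\le1$. There is a Lipschitz function $\mathcal G(\tau)$ with $|\mathcal G|\le C\|f\|^2$ and
\[
\mathcal G'+[a]^2+\|b\|^2+[c]^2\le C\fe^2,\qquad \fe:=\|f^\perp\|+\delta\|f\|+\|\jv^{-3}S\| .
\]
\end{lemma}

\begin{proof}
Let $\Psi(\tau,y,\xi)$ be specular and polynomial in $\xi$ of degree at most three. Norms of $\Psi$ mean norms of its coefficients, and derivatives are taken at fixed $\xi$. Put $(f,\Psi)=\iint f\Psi\sqrt{M_{1,T}}$ and $\theta=T^{-1/2}$. Apply \eqref{green} to $\theta\Psi\sqrt{M_{1,T}}$. Derivatives of $T$ contribute $O(\delta\|f\|\|\Psi\|)$, and $L_Mf=L_Mf^\perp$. Since $\theta v=\xi$,
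\begin{equation}\label{W}
\Big|\frac d{d\tau}(f,\theta\Psi)-(f,\theta\p_\tau\Psi)-(\PP f,\xi\cdot\nabla_y\Psi)\Big|\le C\fe\|\Psi\|_{H^1}.
\end{equation}

\textit{Time derivatives.} Take $\Psi=\sqrt T\,g$ and $\Psi=\sqrt T\,g(|\xi|^2-3)$ with $g\in H^1$. By parity, only $b$ appears in the third term of \eqref{W}. Next take $\Psi=\sqrt T\,u\cdot\xi$ with $u\in\mathcal X$, which is specular. The third term is then $\int(a+\sqrt{2/3}\,c)\Div(\sqrt Tu)$, and \eqref{div} applies. These choices bound $\p_\tau a,\p_\tau c$ in $(H^1)'$ and $\p_\tau b$ in $\mathcal X'$. Let $\phi_a,\phi_c$ be given by \eqref{neu} and $\phi_b$ by \eqref{sp}. Lemma \ref{ell} yields
\begin{equation}\label{dt}
\|\p_\tau\phi_a\|_{H^1}+\|\p_\tau\phi_c\|_{H^1}\le C(\|b\|+\fe),\qquad \|\p_\tau\phi_b\|_{H^1}\le C([a]+[c]+\fe).
\end{equation}

\textit{Test functions.} Following \cite{EGKM} for $a,c$ and \cite{CK} for $b$, set
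\begin{gather*}
\Psi_a=\nabla\phi_a\cdot\xi\,(10-|\xi|^2),\qquad \Psi_c=\nabla\phi_c\cdot\xi\,(|\xi|^2-5),\\
\Psi_b=\ns\phi_b:\xi\otimes\xi-\Div\phi_b .
\end{gather*}
The Neumann condition makes $\Psi_a$ and $\Psi_c$ specular. If $E$ is symmetric and $En\parallel n$, then $E:R_y\xi\otimes R_y\xi=E:\xi\otimes\xi$, so $\Psi_b$ is specular too. All three are bounded in $H^1$ and Lipschitz in $\tau$ with values in $L^2$. After mollification in $\tau$ they are admissible in \eqref{W}.

The Gaussian means of $|\xi|^2,|\xi|^4,|\xi|^6$ are $3,15,105$, and that of $\xi_i\xi_j\xi_k\xi_l$ is $\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}$. Therefore
\begin{equation}\label{moments}
\begin{gathered}
(\PP f,\xi\cdot\nabla\Psi_a)=-5[a]^2,\qquad (\PP f,\xi\cdot\nabla\Psi_c)=-\tfrac{10}{\sqrt6}[c]^2,\\
(\PP f,\xi\cdot\nabla\Psi_b)=2\int b\cdot\Div\ns\phi_b=-2\|b\|^2 .
\end{gathered}
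\end{equation}
Now consider $(f,\theta\p_\tau\Psi)$. For $\Psi_c$ it involves only $f^\perp$, and for $\Psi_a$ only $b$ and $f^\perp$. For $\Psi_b$ it involves $f^\perp$ and the term $\sqrt{2/3}\int\theta c\Div\p_\tau\phi_b$. By \eqref{div} with $u=\theta\p_\tau\phi_b$, this term is at most $C([c]+\delta\|f\|)\|\p_\tau\phi_b\|_{H^1}$.

Let $\mathcal G_\bullet=(f,\theta\Psi_\bullet)$, so that $|\mathcal G_\bullet|\le C\|f\|^2$. From \eqref{W}--\eqref{moments},
\begin{align*}
\mathcal G_c'+\tfrac{10}{\sqrt6}[c]^2&\le C\fe\,([c]+\|b\|+\fe),\\
\mathcal G_b'+2\|b\|^2&\le C\fe\|b\|+C([c]+\fe)([a]+[c]+\fe),\\
\mathcal G_a'+5[a]^2&\le C\fe[a]+C(\|b\|+\fe)^2 .
\end{align*}
Add these with weights $1,\sigma^2,\sigma^3$, and use $C\sigma^2[c][a]\le\sigma^3[a]^2+C^2\sigma[c]^2$. For small fixed $\sigma$, the terms without $\fe$ on the right are absorbed. Young's inequality handles the rest, and we take $\mathcal G=\sigma^{-3}(\mathcal G_c+\sigma^2\mathcal G_b+\sigma^3\mathcal G_a)$.
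\end{proof}

\subsection{$L^\infty$ estimate}

\begin{lemma}\label{linf}
For $0\le\lambda\le\nu_0/2$,
\[
\sup_\tau e^{\lambda\tau}\|wf\|_\infty\le C\|wf(0)\|_\infty+C\sup_\tau e^{\lambda\tau}\big(\|w\jv^{-1}S\|_\infty+\|f\|\big).
\]
\end{lemma}

\begin{proof}
Let $h=e^{\lambda\tau}w|f|$ and $J=\|wf(0)\|_\infty+\sup_\tau e^{\lambda\tau}\|w\jv^{-1}S\|_\infty$. Duhamel's formula and \eqref{grad} give $h\le CJ+\mathcal Th$, where
\[
\mathcal Th(\tau,y,v)=\int_0^\tau e^{-\nu_0s/2}\int k\big(V(-s;y,v),u\big)\,h\big(\tau-s,X(-s;y,v),u\big)\dd u\dd s .
\]
The positive operator $\mathcal T$ is bounded on $L^\infty$. It acts on almost everywhere inequalities because the flow preserves null sets. Define $\mathcal T_N$ by imposing in addition $1/N\le s\le N$, $|v|\le N$, $|u|\le N$ and $k\le N$. The bounds on $k$ show that $\|\mathcal T-\mathcal T_N\|_{L^\infty\to L^\infty}\to0$ as $N\to\infty$. Iterating once,
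\[
h\le CJ+o(1)\|h\|_\infty+\mathcal T_N^2h .
\]
In $\mathcal T_N^2h$, apply Lemma \ref{billiard} to the intermediate velocity, and then the Cauchy--Schwarz inequality. This gives $\mathcal T_N^2h\le C_N\sup_\tau e^{\lambda\tau}\|f\|$. Fix $N$ large and absorb the $o(1)$ term.
\end{proof}

\subsection{Solvability of the cell problem}
For a constant state $U=(\rho,T)$ let $\cA_UG=v\cdot\nabla_yG-2Q(M_U,G)$ on $Y\times\R^3$. For $\frac12<\beta<1$ let $X_U^\beta$ be the space with norm $|G|_X=\|M_U^{-\beta}G\|_\infty$. Call $G$ \emph{neutral} if $\overline{\psi G}=0$. Every $\cA_UG$ and every $Q(G_1,G_2)$ is neutral, and $\cA_U$ annihilates $\psi M_U$.

\begin{lemma}\label{celllem}
Fix $U_0$ and $\beta$, and let $X=X_{U_0}^\beta$. There is $\lambda_0>0$ such that the following holds for $U$ near $U_0$ and $0\le\lambda\le\lambda_0$.

{\rm(a)} For neutral $G(0)$ and $H(\tau)$, the solution of $\p_\tau G+\cA_UG=H$ satisfies
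\[
\sup_{\tau\ge0}e^{\lambda\tau}|G|_X\le C|G(0)|_X+C\sup_{\tau\ge0}e^{\lambda\tau}|\jv^{-1}H|_X .
\]

{\rm(b)} For neutral $H$, the equation $\cA_UG=H$ has a unique neutral solution $G=\cA_U^{-1}H\in X$, and $|G|_X\le C|\jv^{-1}H|_X$.

Both solution operators depend smoothly on $U$ in these norms.
\end{lemma}

\begin{proof}
First let $U=U_0$. Then $f=G/\sqrt M$ solves \eqref{lin} with $m=1$, $S=H/\sqrt M$ and $\vartheta=(\beta-\frac12)/(2T)$. It exists because $K$ is bounded. Neutrality is preserved and means $\int a=\int c=0$. Poincar\'e's inequality on $Y$ then gives $\|a\|\le C[a]$ and $\|c\|\le C[c]$.

Add a small multiple of Lemma \ref{macro}, with $\delta=0$, to the $L^2$ identity. We obtain $\mathcal E\asymp\|f\|^2$ with $\mathcal E'+c_1\mathcal E\le C\|S\|^2$ and $c_1>0$. Gronwall's lemma and Lemma \ref{linf} give (a).

For (b), solve with the time-independent source $H$ and $G(0)=0$. By (a) with $\lambda=0$, $G$ is bounded. By (a) with $\lambda=\lambda_0$, the difference $G(\tau+s)-G(\tau)$ decays exponentially in $\tau$, uniformly in $s\ge0$. So $G$ converges to a stationary solution. Uniqueness also follows from (a).

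Finally, $\cA_U=\cA_{U_0}-2Q(M_U-M_{U_0},\cdot)$. Since $\beta<1$, the map $U\mapsto M_U\in X$ is smooth near $U_0$. By \eqref{bil}, a Neumann series gives the remaining assertions.
\end{proof}

\section{Remainder estimate and proof of Theorem \ref{thm1}}\label{s4}

\subsection{Proof of Theorem \ref{thm1}(i)}
Lemma \ref{celllem} with $U=(\rho,1)$ and $\beta=3/4$ solves \eqref{cell} and shows that $\sK$ is smooth. For $\Xi=(\Xi_1,\Xi_2)\in\R^6$ put $s=\sum\Xi_i\cdot s_i$ and $f=\sum\Xi_i\cdot\chi_i$. The $L^2$ identity gives
\begin{equation}\label{diss}
\Xi\cdot\sK\Xi=\overline{sf}=\rho\,\overline{fLf}\ge0 .
\end{equation}
If this vanishes, then $f=(a+b\cdot v+c|v|^2)\sqrt\mu$ and $v\cdot\nabla_yf=s$. Comparing coefficients, $\nabla c=\frac12\Xi_2$ and $\nabla a=\Xi_1-\frac52\Xi_2$. Since $a,c$ are periodic on the connected set $\R^3\setminus\cO$, we get $\Xi=0$.

Symmetry is the usual Onsager argument. Let $\tilde s,\tilde f$ correspond to another vector $\tilde\Xi$. The function $\check f(y,v)=f(y,-v)$ solves $-v\cdot\nabla_y\check f+\rho L\check f=-s$. Hence $-\overline{\tilde sf}=\overline{\tilde s\check f}=-\overline{s\tilde f}$.

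Write $M_{\rho,T}=e^{\Lambda\cdot\psi}$ with $\Lambda\in\R\times(-\infty,0)$, and let $W(\Lambda)=\overline{\psi M}=(\rho,\frac32\rho T)$. Then $W'=\overline{\psi\otimes\psi\,M}$ is positive definite. Define the $6\times6$ matrix $\mathbb D(\Lambda)$ by
\[
\mathbb D\nabla\Lambda=\overline{v\psi\,\cA^{-1}(v\cdot\nabla_xM)},\qquad v\cdot\nabla_xM=(v\cdot\nabla\Lambda)\cdot\psi\,M .
\]
Under $\xi=v/\sqrt T$ and conjugation by $\sqrt{\mu(\xi)}$, the operator $\cA$ becomes $\sqrt T(\xi\cdot\nabla_y+\rho L)$. Also $\nabla\log M=\nabla\log p+\frac12(|\xi|^2-5)\nabla\log T$. It follows that $-\mathbb D\nabla\Lambda=(j,\frac52Tj+q)$, and that $\mathbb D$ is congruent to $\rho\sqrt T\,\sK$. Thus \eqref{DF}--\eqref{flux} reads
\begin{equation}\label{par}
\p_tW(\Lambda)=\Div(\mathbb D\nabla\Lambda),
\end{equation}
with $W'$ and $\mathbb D$ symmetric and positive definite. This system is parabolic in the sense of Petrovskii, and local smooth solutions exist by \cite[Chapter 15]{Tay}. \qed

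\subsection{Approximate solution}
From now on $U=(\rho,T)$ is the solution in Theorem \ref{thm1}(ii), and $w=e^{|v|^2/(8\max T)}$.

\begin{lemma}\label{app}
On $[0,t_*/\e^2]\times\Om_{1/\e}\times\R^3$ there is $F_{\rm app}=M+\e\tilde F$ with $\tilde F|_{\tau=0}=0$ and
\[
|\tilde F|\le CM^{3/4},\qquad |\mathrm{Err}|\le C\e^8\jv w^{-1},\qquad \mathrm{Err}:=DF_{\rm app}-Q(F_{\rm app},F_{\rm app}).
\]
Moreover, for some $\lambda>0$ and some smooth $\Lambda_1(t,x)$,
\begin{equation}\label{first}
\big|\tilde F+\cA^{-1}(v\cdot\nabla_xM)-(\Lambda_1\cdot\psi)M\big|\le C(\e+e^{-\lambda\tau})w^{-1}.
\end{equation}
Functions of $(t,x)$ are evaluated at $(\e^2\tau,\e y)$.
\end{lemma}

\begin{proof}
We use two classes of functions, periodic in $y$.

A \emph{profile} $G(t,x,y,v)$ is, near each $(t_0,x_0)$ and for each $\beta\in(\frac12,1)$, a smooth function of $(t,x)$ with values in $X^\beta_{U(t_0,x_0)}$.

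A \emph{layer} $B(\tau,x,y,v)$ has the following property. For each $x_0$ and $\beta$ there is $\lambda>0$ such that $e^{\lambda\tau}B$ is, near $x_0$, a smooth function of $x$ with values in the bounded $X^\beta_{U(0,x_0)}$-valued functions of $\tau\ge0$.

Both classes are stable under $x$-derivatives, under multiplication by polynomials in $v$, under $Q$, and under the solution operators of Lemma \ref{celllem}. Profiles are also stable under $\p_t$. Layers are also stable under multiplication by $\tau$ and under $Q$ with a profile at $t=0$. These functions have representatives that are smooth in the slow variables for almost every value of the others. We may therefore set $(t,x)=(\e^2\tau,\e y)$, and the chain rule holds along trajectories.

\textit{Profiles.} Let $F_0=M$ and $F_{-1}=0$. We require, for $k\ge1$,
\begin{equation}\label{Ek}
\cA F_k=-\p_tF_{k-2}-v\cdot\nabla_xF_{k-1}+\sum_{i=1}^{k-1}Q(F_i,F_{k-i}).
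\end{equation}
Write $F_k=F_k^\circ+(\Lambda_k\cdot\psi)M$ with $F_k^\circ$ neutral. Suppose that $F_0,\dots,F_{k-1},F_k^\circ$ are known, that \eqref{Ek} holds up to order $k$, and that
\begin{equation}\label{solv}
\p_t\overline{\psi F_{k-1}}+\Div\overline{v\psi F_k^\circ}=0 .
\end{equation}
For $k=1$ we have $F_1^\circ=-\cA^{-1}(v\cdot\nabla_xM)$, and \eqref{solv} is \eqref{par}.

By \eqref{solv} and parity, the right side of \eqref{Ek} at order $k+1$ is neutral for every choice of $\Lambda_k$. It therefore determines $F_{k+1}^\circ$. For $k\ge2$ this function is affine in $(\Lambda_k,\nabla\Lambda_k)$. For $k=1$ there is also the quadratic source $Q(IM,IM)$, where $I=\Lambda_1\cdot\psi$. Expanding $Q(Me^{\sigma I},Me^{\sigma I})=0$ to second order in $\sigma$ gives $Q(IM,IM)=\cA(\frac12I^2M)$. Its contribution to $F_2^\circ$ is thus even in $v$ and carries no flux. In all cases, \eqref{solv} at order $k+1$ takes the form
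\[
\p_t(W'\Lambda_k)=\Div(\mathbb D\nabla\Lambda_k+\mathbb B_k\Lambda_k+h_k)
\]
with known smooth $\mathbb B_k,h_k$. This linear parabolic system has a smooth solution on $[0,t_*]$ for any smooth $\Lambda_k|_{t=0}$.

\textit{Layers.} Let $B_0=0$. With $\cA$, $M$ and $W'$ frozen at $t=0$, we require
\begin{gather*}
\p_\tau B_k+\cA B_k=H_k,\qquad B_k|_{\tau=0}=-F_k|_{t=0},\\
H_k=-v\cdot\nabla_xB_{k-1}+\sum_{r=1}^{k-1}Q\Big(B_{k-r}+2\sum_{i+2l=k-r}\frac{\tau^l}{l!}\p_t^lF_i\big|_{t=0},\;B_r\Big).
\end{gather*}
The source $H_k$ is a layer, determined by the terms of order less than $k$. Define $\Theta_k(\tau,x)$ by $W'\Theta_k=-\int_\tau^\infty\overline{\psi H_k}$. Choose $\Lambda_k|_{t=0}=-\Theta_k|_{\tau=0}$, which fixes $F_k$. Then the problem for $B_k-(\Theta_k\cdot\psi)M$ has neutral source and neutral datum. By Lemma \ref{celllem}(a), $B_k$ is a layer. This closes the induction.

\textit{Truncation.} Take a smooth cutoff $\zeta(t)$ equal to $1$ near $t=0$, supported where $T(t,x)\ge\frac9{10}T(0,x)$ for all $x$. Set
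\[
F_{\rm app}=M+\sum_{k=1}^7\e^k(F_k+\zeta B_k).
\]
By compactness, $|F_k|\le CM^{3/4}$ and $|B_k|\le Ce^{-\lambda\tau}(M|_{t=0})^{9/10}$. On the support of $\zeta$ we have $(M|_{t=0})^{9/10}\le CM^{3/4}$. This gives the bound on $\tilde F$ and \eqref{first}.

In $\mathrm{Err}$, expand $F_i(\e^2\tau,\cdot)$ by Taylor's formula wherever it multiplies a layer. The powers of $\tau$ are absorbed by $e^{-\lambda\tau}$, and all terms of order at most $\e^7$ cancel by construction. The terms created by $\zeta$ are exponentially small in $\e^{-2}$. Estimate \eqref{bil} bounds what remains.
\end{proof}

\subsection{Remainder estimate}
Put $\tilde f=\tilde F/\sqrt M$, so that $|\tilde f|\le Cw^{-1}$. Let $\ell=\e^{-1/4}$ and
\[
\mathfrak m=\mathbf 1_{|v|\le\ell}\,D\log\sqrt M=\tfrac12\mathbf 1_{|v|\le\ell}\,(\e\,v\cdot\nabla_x\Lambda+\e^2\p_t\Lambda)\cdot\psi .
\]

\begin{lemma}\label{rem}
Let $\e$ be small and $wS$ bounded. The problem
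\begin{equation}\label{feq}
Df+L_Mf=-\mathfrak mf+2\e\Gamma_M(\tilde f,f)+S,\qquad f|_{\tau=0}=0,
\end{equation}
has a unique solution on $[0,t_*/\e^2]$ with $wf$ bounded. It satisfies $\|wf\|_\infty\le C\e^{-7/2}\|wS\|_\infty$, where the norms include the supremum in $\tau$.
\end{lemma}

\begin{proof}
We have $|\mathfrak m|\le C\e\ell^2\jv=C\e^{1/2}\jv$. By \eqref{grad} and \eqref{bil}, Duhamel's formula is a contraction on short time intervals. This gives existence and uniqueness.

The leading part of $\mathfrak m$ is odd in $v$, while $\PP f$ is even except for the term $b\cdot\xi$. Splitting $f=\PP f+f^\perp$ therefore gives
\[
\Big|\iint\mathfrak mf^2\Big|\le C\e\|f\|\big(\|b\|+\|f^\perp\|\big)+C\e^2\|f\|^2+C\e^{1/2}\|f^\perp\|_\nu^2 .
\]
By \eqref{bil2} and $\PP\Gamma_M=0$,
\[
\e\Big|\iint\Gamma_M(\tilde f,f)f\Big|\le C\e\big(\|f\|+\|f^\perp\|_\nu\big)\|f^\perp\|_\nu .
\]
For small $\e$, the $L^2$ identity yields
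\begin{equation}\label{en}
\frac d{d\tau}\|f\|^2+c_0\|f^\perp\|_\nu^2\le C\e\|f\|\|b\|+C\e^2\|f\|^2+2\|S\|\|f\| .
\end{equation}
Now apply Lemma \ref{macro} with $\delta=C\e$, taking the whole right side of \eqref{feq} as the source:
\begin{equation}\label{fric}
\mathcal G'+\|b\|^2\le C\big(\|f^\perp\|_\nu^2+\e^2\|f\|^2+\|S\|^2\big).
\end{equation}
Fix $\sigma>0$ small, independent of $\e$, so that $\mathcal E=\|f\|^2+\sigma\mathcal G\asymp\|f\|^2$ and $\sigma C\le c_0$. Add $\sigma$ times \eqref{fric} to \eqref{en}. The first term on the right of \eqref{en} is at most $\sigma\|b\|^2+C_\sigma\e^2\|f\|^2$. Hence
\[
\mathcal E'\le C\e^2\mathcal E+C\e^{-2}\|S\|^2 .
\]
On $[0,t_*/\e^2]$ we obtain $\|f\|\le C\e^{-2}\sup_\tau\|S\|\le C\e^{-7/2}\|wS\|_\infty$, because $|\Om_{1/\e}|\le\e^{-3}$. Finally, Lemma \ref{linf} gives
\[
\|wf\|_\infty\le C\e^{1/2}\|wf\|_\infty+C\|wS\|_\infty+C\sup_\tau\|f\| ,
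\]
and the first term is absorbed.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}(ii)}
\textit{Existence.} The function $F=F_{\rm app}+Z$ solves the problem if $Z|_{\tau=0}=0$ and
\begin{equation}\label{Z}
DZ-2Q(M,Z)=2\e Q(\tilde F,Z)+Q(Z,Z)-\mathrm{Err}.
\end{equation}
Let $\mathcal Kr=2Q(M,r)+\nu r$. Since $M\le Cw^{-2}$, we may compare the gain and loss parts of $\mathcal K$ with those for the Maxwellian $w^{-2}$. The unweighted form of \eqref{grad} then gives $\|w\mathcal Kr\|_\infty\le C\|wr\|_\infty$.

Fix a large constant $\ell_0$. Given $r$, let $f[r]$ solve \eqref{feq} with $S=\mathbf 1_{|v|\le\ell_0}M^{-1/2}\mathcal Kr$, and put $Z[r]=\sqrt Mf[r]+r$. These maps are linear, and Lemma \ref{rem} gives
\begin{equation}\label{fr}
\|wf[r]\|_\infty+\|wZ[r]\|_\infty\le C_{\ell_0}\e^{-7/2}\|wr\|_\infty .
\end{equation}
Define $\mathcal Nr$ as the solution, with zero datum, of
\[
(D+\nu)\mathcal Nr=\mathbf 1_{|v|>\ell_0}\mathcal Kr-\mathbf 1_{|v|>\ell}f[r]\,D\sqrt M+2\e Q(\tilde F,r)+Q(Z[r],Z[r])-\mathrm{Err}.
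\]
If $r=\mathcal Nr$, then adding $\sqrt M$ times \eqref{feq} to this equation shows that $Z[r]$ solves \eqref{Z}.

A source bounded by $\jv w^{-1}$ produces a solution bounded by $Cw^{-1}$. Also $\mathbf 1_{|v|>\ell}|D\sqrt M|\le Ce^{-c_2\ell^2}$ for some $c_2>0$. By \eqref{bil} and \eqref{fr},
\[
\|w\mathcal Nr\|_\infty\le\Big(\frac C{\ell_0}+C_{\ell_0}\e^{-7/2}e^{-c_2/\sqrt\e}+C\e+C_{\ell_0}\e^{-7}\|wr\|_\infty\Big)\|wr\|_\infty+C_1\e^8,
\]
and differences obey the corresponding estimate. Choose $\ell_0$ with $C/\ell_0\le1/4$, and then $\e$ small. The map $\mathcal N$ is a contraction of the ball $\|wr\|_\infty\le2C_1\e^8$. Its fixed point gives a solution with
\[
|F^\e-F_{\rm app}|\le C\e^{9/2}w^{-1}.
\]
With Lemma \ref{app}, this proves \eqref{rate}. The functions $M$ and $(\Lambda_1\cdot\psi)M$ are even in $v$. Hence \eqref{weak} follows from \eqref{first}, averaging in $y=x/\e$, and the identity $-\mathbb D\nabla\Lambda=(j,\frac52Tj+q)$.

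\textit{Uniqueness and positivity.} Consider solutions bounded by $Ce^{-\gamma\jv^2}$. Let $u$ be either the modulus of the difference of two of them, or the negative part of one of them. Along trajectories,
\[
Du\le C\,\widetilde Q\big(u,e^{-\gamma\jv^2}\big),
\]
where $\widetilde Q$ is $Q$ with all four terms given a plus sign. Suppose $u(\tau_0)=0$. Let $\gamma(\tau)=\gamma-N(\tau-\tau_0)$, and let $J$ be the supremum of $e^{\gamma(\tau)\jv^2}u$ over $0\le\tau-\tau_0\le\gamma/(2N)$. Conservation of energy in collisions gives
\[
u(\tau)\le CJ\int_{\tau_0}^\tau\jv e^{-\gamma(s)\jv^2}\dd s\le\frac{CJ}Ne^{-\gamma(\tau)\jv^2}.
\]
For $N>C$ we get $J=0$. The time step does not depend on $\tau_0$, so $u\equiv0$. \qed

\section{Dense gas limit and proof of Theorem \ref{thm2}}\label{s5}

Let $\rho\ge1$ and let $e,e'$ be unit vectors. For $f=e'\cdot\chi_i$ and specular $\Psi$, formula \eqref{green} becomes
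\begin{equation}\label{stat}
-\int_Y\langle f,v\cdot\nabla_y\Psi\rangle+\rho\int_Y\langle f,L\Psi\rangle=\int_Y\langle e'\cdot s_i,\Psi\rangle .
\end{equation}
The right side vanishes when $\Psi$ is even in $v$. Take $\Psi=\Psi_b\sqrt\mu$. By \eqref{moments} and Lemma \ref{ell},
\[
\|b\|\le C\rho\|f^\perp\| .
\]
By \eqref{diss}, $\rho\|f^\perp\|^2$ is at most $C\|b\|$ if $i=1$, and at most $C\|f^\perp\|$ if $i=2$. Therefore
\begin{equation}\label{unif}
\|f^\perp\|\le C\quad(i=1),\qquad \rho\|f^\perp\|+\|b\|\le C\quad(i=2).
\end{equation}
In particular $\sK_{12}=O(1)$.

By \cite{DG}, $\hat A=L^{-1}A$ and $\hat s=L^{-1}s_2$ are radial functions times $A$ and $s_2$. Since $\nu\hat A=A+K\hat A$, we have $\jv\hat A\in L^2_v$, and likewise for $\hat s$. Isotropy gives
\[
\langle A_{kl},\hat A_{ij}\rangle=\eta\big(\delta_{ki}\delta_{lj}+\delta_{kj}\delta_{li}-\tfrac23\delta_{kl}\delta_{ij}\big),\qquad \int s_2\otimes\hat s\dd v=\kappa I .
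\]

\textit{Estimate of $\sK_{11}$.} Take $i=1$. Problem \eqref{stokes} is solvable by Lemma \ref{korn}, and its solution is smooth \cite{SS}. The matrix $E=\ns u$ is trace free. The functions $\pi\sqrt\mu$, $u\cdot v\sqrt\mu$ and $E:\hat A$ are specular. The first two give
\[
\int_Yb\cdot\nabla\pi=0,\qquad \int_Y\langle f,E:A\rangle=-\int_Ye'\cdot u .
\]
For the third, $\langle\PP f,v\cdot\nabla_y(E:\hat A)\rangle=2\eta\,b\cdot\Div E=\eta\,b\cdot(\nabla\pi-e)$. Thus \eqref{stat} gives
\[
\eta\int_Ye\cdot b=\rho\int_Ye'\cdot u+O(\|f^\perp\|).
\]
By \eqref{unif}, this is $\eta\,e\cdot\sK_{11}e'=\rho\,e'\cdot\mathsf Se+O(1)$.

\textit{Estimate of $\sK_{22}$.} Take $i=2$, and let $\varphi$ solve \eqref{harm}. Testing with $\varphi(|v|^2-5)\sqrt\mu$ gives $\int_Y\nabla\varphi\cdot\langle f,s_2\rangle=0$. The function $\Psi=(e+\nabla\varphi)\cdot\hat s$ is specular. By parity and isotropy, $\langle\PP f,v\cdot\nabla_y\Psi\rangle$ is a multiple of $\Delta\varphi=0$. Thus \eqref{stat} gives
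\[
\rho\int_Ye\cdot\langle f,s_2\rangle=\kappa\int_Ye'\cdot(e+\nabla\varphi)+O(\|f^\perp\|).
\]
By \eqref{unif}, this is $\rho\,e\cdot\sK_{22}e'=\kappa\,e'\cdot\mathsf He+O(1/\rho)$. Theorem \ref{thm2} follows. \qed

\end{document}
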